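\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\co}{\mathfrak{co}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}(\g)}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Stability of conformal and isometric mappings of Carnot groups}
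\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on every Carnot group of dimension at least three, a $(1+\eps)$-quasiconformal mapping differs locally from a conformal mapping by $O(\eps)$, and that the geometric rigidity estimate of Friesecke, James and M\"uller holds in $L^p$ whenever $1<p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Liouville's theorem on conformal mappings holds in all Carnot groups of dimension at least three.
L.~Capogna and M.~G.~Cowling \cite{CC} showed that $1$-quasiconformal mappings are smooth, and Cowling and A.~Ottazzi \cite{CO1} showed that they are affine or come from the action of a simple Lie group of real rank one.
In \cite{CO2}, Cowling and Ottazzi went on to prove that globally defined quasiconformal mappings of class $C^2$ are affine when the group is rigid.
These are exact statements, and they give no estimate for a nonsmooth mapping that just fails to be conformal.
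In this paper we prove such estimates, of the optimal order, for all Carnot groups, rigid or not.

In Euclidean space, there are two basic results of this kind.
The first is the stability theorem of Yu.~G.~Reshetnyak \cite{Re}: a mapping with distortion $1+\eps$ is within $O(\eps)$ of a M\"obius transformation.
The second is the estimate of G.~Friesecke, R.~D.~James and S.~M\"uller \cite{FJM}, which extends work of F.~John \cite{John}: the $L^2$ distance of a gradient from a single rotation is bounded by a multiple of its $L^2$ distance from the set of all rotations.
See \cite{CS} for other exponents and \cite{FZ} for a conformal version.

For the Heisenberg groups, stability theorems for isometries and for conformal mappings were proved by N.~Arcozzi and D.~Morbidelli \cite{AM}, by D.~V.~Isangulova \cite{Is}, and by Isangulova and S.~K.~Vodopyanov \cite{IV}.
These papers assume a pointwise bound on the distortion, and use the explicit structure of the Heisenberg groups.
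As far as we know, neither of the two Euclidean results has been proved for general Carnot groups, and the second has not been proved for the Heisenberg groups.

We prove both.
Write $df$ for the Pansu differential of $f$, and $\kappa B$ for a fixed enlargement of a ball $B$.
Theorem \ref{thm:conformal} states that if $f$ is $(1+\eps)$-quasiconformal in $\kappa B$ and $\eps$ is small, then there is a conformal mapping $\Psi$ such that
\[
\frac1{|B|}\int_B \bigl(1+\|d(\Psi\circ f)-I\|\bigr)^{c/\eps}\le 2 .
\]
Moreover, $\Psi\circ f$ is uniformly within $O(\eps)$ of the identity in exponential coordinates, and $\Psi$ may be taken to be affine when $f$ is globally defined.
Theorem \ref{thm:rigidity} states that if $1<p<\infty$ and $f$ is any Sobolev mapping, then
\[
\min_{R\in\SO}\|df-R\|_{L^p(B)}\le C\,\|\dist(df,\SO)\|_{L^p(\kappa B)},
\]
where $\SO$ is the group of orientation-preserving isometric automorphisms.

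Two Euclidean tools are not at our disposal.
First, the equations for conformal vector fields depend on the group, and there is no one explicit Korn inequality to start from.
We replace this with a compactness argument, whose only algebraic input is the Liouville theorem.
Second, the proof in \cite{FJM} begins by truncating a Sobolev mapping to a Lipschitz mapping, but Lipschitz mappings into Carnot groups need not have Lipschitz extensions \cite{RW}.
We show that they do have extensions which, although no longer contact, have a bounded horizontal derivative and a bounded divergence-free substitute for the cofactor matrix.
This construction applies the centre of mass mollification of B.~Kleiner, M\"uller and X.~Xie \cite{KMX2} at a variable scale.
The use of the cofactor matrix to compare a mapping with a harmonic function is taken from \cite{Re, FJM}.

Our results concern mappings that are close to conformal or isometric.
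They do not settle the conjecture, stated in \cite{KMX1}, that all quasiconformal mappings of rigid groups are smooth.
Also, Theorem \ref{thm:conformal} is for injective mappings only, unlike Reshetnyak's theorem; Theorem \ref{thm:rigidity} has no such restriction.

The remainder of this section fixes notation and records the known results that we use.
In Section 2 we linearise near the identity, and in Section 3 we treat quasiconformal mappings.
Section 4 contains the extension theorem, which we apply in Section 5 to prove the rigidity estimate.

\subsection{Carnot groups}
Throughout, $G$ is a Carnot group of dimension at least $3$, with Lie algebra $\g=\g_{-1}\oplus\dots\oplus\g_{-\ell}$, identity $e$, dilations $\delta_s$ and Carnot--Carath\'eodory distance $\varrho$.
Its homogeneous dimension $Q$ is at least $3$.
We write $\pi_j$ for the projection onto $\g_{-j}$, and identify elements of $\g$ with left-invariant vector fields.
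Let $X_1,\dots,X_d$ be an orthonormal basis of $\g_{-1}$.
For functions $v$ and $\Gamma$ with values in $\g_{-1}$ and $\End(\g_{-1})$, we denote by $\nabla v$ the linear map $X\mapsto Xv$ on $\g_{-1}$, and set $\dv\Gamma=\sum_iX_i(\Gamma X_i)$ and $\Delta v=\dv\nabla v$.
Sobolev spaces are defined using horizontal derivatives.

If $B$ is the ball $B(x,r)$, then $\kappa B$ means $B(x,\kappa r)$, and $\Lambda_B$ is the map $y\mapsto x\,\delta_ry$.
We abbreviate $B(e,r)$ to $B_r$.
A \emph{similarity} is a composition of a left translation, a dilation and an isometric automorphism.
Constants, including those implicit in $\lesssim$ and $O(\cdot)$, depend only on $G$, its metric and the exponent $p$, unless we say otherwise.

A strata-preserving endomorphism $A$ of $\g$ is a polynomial function of its restriction to $\g_{-1}$, and we identify the two.
We write $\|A\|$ and $|A|$ for the operator and Hilbert--Schmidt norms of this restriction, and $J(A)$ for the determinant of $A$ on all of $\g$.
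The adjugate of $A$ on $\g$ preserves $\g_{-1}$, and we define $\cof A$ to be the transpose of its restriction to $\g_{-1}$.
Let $\SO$ be the compact group of those $A$ that are isometric on $\g_{-1}$ and satisfy $J(A)=1$.
Then $\cof R=R$ for all $R\in\SO$.

We give $\g_{-j}$ the inner product that it inherits as a quotient of $\g_{-1}^{\otimes j}$.
Then $A$ has norm at most $\|A\|^j$ on $\g_{-j}$, and so
\begin{equation}\label{eq:J}
|J(A)|\le \bigl|\det(A|_{\g_{-1}})\bigr|\,\|A\|^{Q-d}\le\|A\|^Q .
\end{equation}
If $A$ is invertible, it follows that $|J(A)|\ge\|A^{-1}\|^{-Q}$.

\subsection{Sobolev and quasiconformal maps}
Let $\Omega$ be a connected open subset of $G$.
A map $f$ in the Sobolev space $W^{1,p}(\Omega;G)$ has an approximate Pansu differential $df$ almost everywhere.
This is a strata-preserving endomorphism of $\g$, and on $\g_{-1}$ it equals $\nabla(\pi_1\log f)$.
If $\Omega=B_{50}$, then the Poincar\'e inequality implies that
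\begin{equation}\label{eq:pointwise}
\varrho(f(x),f(y))\lesssim\varrho(x,y)\bigl(\mathcal M|df|(x)+\mathcal M|df|(y)\bigr)
\end{equation}
for all $x$ and $y$ in $B_5$ outside a null set.
Here $\mathcal M$ is the Hardy--Littlewood maximal operator, and $df$ is extended by $0$.
See \cite{KMX2, HaK, HKST} for these facts.

A quasiconformal map $f$ of $\Omega$ onto an open subset of $G$ and its inverse are locally in $W^{1,Q}$ and preserve null sets.
Their differentials are invertible almost everywhere, and the chain rule holds, as does the change of variables formula with Jacobian $|J(df)|$.
We say that $f$ is \emph{$\lambda$-quasiconformal} if $\|df\|\,\|(df)^{-1}\|\le\lambda$ almost everywhere.
Maps that are $\lambda$-quasiconformal in the metric sense of \cite{CO2} have this property.
There is a constant $\kappa_0$ such that $2$-quasiconformal maps of $\kappa_0B$ are uniformly quasisymmetric on $B$, for all balls $B$.
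See \cite{Pansu, HeK, HKST}.

\subsection{Conformal maps and vector fields}
We regard a function $V:\Omega\to\g$ as a vector field, using the left-invariant frame, and write $\Exp(tV)$ for its local flow.
For $X\in\g_{-1}$, the commutator of the vector fields $X$ and $V$ is
\[
DV(X)=XV+[X,V].
\]
Thus $DV$ takes values in $\operatorname{Hom}(\g_{-1},\g)$.
This space contains the skew-symmetric endomorphisms $\so$ of $\g_{-1}$, and $\co=\R I+\so$.
The flow of a smooth field $V$ is conformal if and only if $DV$ takes values in $\co$, and isometric if and only if $DV$ takes values in $\so$.

The following theorem collects the results of \cite{CC, CO1, LO, OW} that we need.
For the equivalence of the various definitions of $1$-quasiconformality, see \cite{CCLO}.

\begin{theorem}\label{thm:Liouville}
Every $1$-quasiconformal map of $\Omega$ is the restriction of an element of a Lie group $\Conf(G)$ that acts on $G\cup\{\infty\}$.
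This is either the group of similarities or a finite extension of a simple Lie group of real rank one acting on the boundary of its symmetric space.
The elements that fix $\infty$ are the similarities, and local isometries are restrictions of similarities.
Every smooth vector field $V$ on $\Omega$ such that $DV$ takes values in $\co$ is the restriction of an element of the Lie algebra $\cf$ of $\Conf(G)$, which consists of polynomial vector fields.
\end{theorem}

The algebra $\cf$ is graded by the dilations.
If $V$ has degree $k$, then $\delta_s^{-1}V(\delta_sx)=s^kV(x)$ and $DV(\delta_sx)=s^kDV(x)$.
The fields of degree at most $0$ generate similarities.
We fix a norm $|\cdot|$ on $\cf$.

In both cases of the theorem, $\Conf(G)$ has the convergence property: every sequence has a subsequence that either converges in $\Conf(G)$ or converges to a constant, locally uniformly off one point.
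Consequently,
\begin{equation}\label{eq:proper}
\text{if $h_k\to\mathrm{id}$ uniformly and $\Phi_k\circ h_k\to\mathrm{id}$ in measure on a ball, then $\Phi_k\to\mathrm{id}$,}
\end{equation}
where $\Phi_k\in\Conf(G)$ and the last convergence is in $\Conf(G)$.

\subsection{Estimates}
We use the Poincar\'e inequality on balls and the local Rellich and Morrey embedding theorems \cite{HaK}.
We also use the John--Nirenberg inequality \cite{Bu}: if the mean oscillation of $w$ is at most $\beta$ on all balls contained in the ball $B$, and $w_B$ is its mean on $B$, then
\begin{equation}\label{eq:JN}
\frac1{|B|}\int_B\exp\bigl(c\,|w-w_B|/\beta\bigr)\le2 .
\end{equation}
Finally, the operators $X_i\Delta^{-1}X_j$ are bounded on $L^p(G)$ when $1<p<\infty$, and $\Delta$ is hypoelliptic \cite{Fo}.
Hence if $r<s$ and $\Delta v=\dv\Gamma$ in $B_s$, then
\begin{equation}\label{eq:CZ}
\|\nabla v\|_{L^p(B_r)}\le C_{r,s}\bigl(\|v\|_{L^p(B_s)}+\|\Gamma\|_{L^p(B_s)}\bigr).
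\end{equation}

\section{Maps close to the identity}

In this section, we show that the displacement of a map that is close to the identity, and nearly conformal or isometric, is approximately a vector field in $\cf$.
We do not assume that the map is contact, as the maps constructed in Section 4 are not.

For a continuous map $h:\Omega\to G$, define $u_h:\Omega\to\g$ by
\[
h(x)=x\exp(u_h(x)).
\]
Suppose that $u_h$ is locally in $W^{1,p}$.
For $X\in\g_{-1}$, let $\omega_h(X)\in\g$ be the derivative $Xh$, left translated to the identity, and set $a_h=\omega_h-I$.
These functions take values in $\operatorname{Hom}(\g_{-1},\g)$.
If $h$ is a Sobolev map, then $\omega_h=df$ with $f=h$.

Write $\Xi(z)=(1-e^{-z})/z$.
By the formula for the derivative of the exponential map,
\[
\omega_h(X)=e^{-\ad u_h}X+\Xi(\ad u_h)Xu_h=X+\Xi(\ad u_h)Du_h(X).
\]
Therefore
\begin{equation}\label{eq:u}
Xu_h=-[X,u_h]+\Xi(\ad u_h)^{-1}a_h(X).
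\end{equation}
In particular, $\nabla\pi_1u_h=\pi_1a_h$, and wherever $|u_h|\le1$,
\begin{equation}\label{eq:layers}
|Du_h-a_h|\lesssim|u_h|\,|a_h|
\qquad\text{and}\qquad
|\nabla\pi_ju_h|\lesssim|\pi_{j-1}u_h|+|a_h| ;
\end{equation}
here $\pi_0=0$.

If $V\in\cf$ is small and $h'=\Exp(V)\circ h$, then Taylor's theorem shows that, at points of $B_6$ where $|u_h|\le1$,
\begin{equation}\label{eq:compose}
\begin{aligned}
u_{h'}&=u_h+V+O\bigl(|V|^2+|V|\,|u_h|\bigr),\\
a_{h'}&=a_h+DV+O\bigl(|V|^2+|V|\,|u_h|+|V|\,|a_h|\bigr).
\end{aligned}
\end{equation}
We use the second formula only when $h$ is a Sobolev map.

\begin{lemma}\label{lem:linear}
Suppose that $1<p<\infty$ and that $\mathfrak m$ is $\co$ or $\so$.
Let $h_k:B_3\to G$ be continuous maps, and write $u_k$ and $a_k$ for $u_{h_k}$ and $a_{h_k}$.
Suppose that $u_k\in W^{1,p}(B_3)$, that $u_k\to0$ uniformly, and that for some positive numbers $M_k$,
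\[
\|u_k\|_{L^p(B_3)}+\|a_k\|_{L^p(B_3)}=O(M_k)
\qquad\text{and}\qquad
\int_{B_3}\dist(a_k,\mathfrak m)=o(M_k).
\]
Then a subsequence of $u_k/M_k$ converges in $L^p(B_2)$ to an element $V$ of $\cf$ such that $DV$ takes values in $\mathfrak m$.
\end{lemma}

\begin{proof}
By \eqref{eq:layers}, the sequence $u_k/M_k$ is bounded in $W^{1,p}(B_3)$.
So a subsequence converges to a function $V$, weakly in this space and strongly in $L^p(B_2)$.
Again by \eqref{eq:layers}, $(Du_k-a_k)/M_k\to0$ in $L^p$, and hence $DV\in\mathfrak m$ almost everywhere.

Left convolution with a smooth approximate identity commutes with $D$.
The smoothed fields are therefore in $\cf$ on $B_2$, by Theorem \ref{thm:Liouville}.
As $\cf$ is finite-dimensional, so is their limit $V$.
\end{proof}

\section{Quasiconformal maps of small distortion}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:conformal}
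There are positive constants $\eps_0$, $\kappa$, $c$ and $C$ with the following property.
Suppose that $B$ is a ball of radius $r$ in $G$, that $0<\eps\le\eps_0$, and that $f:\kappa B\to G$ is $(1+\eps)$-quasiconformal.
Then there exists $\Psi\in\Conf(G)$ such that the map $g=\Psi\circ f$ sends $B$ into $G$ and satisfies
\begin{gather}
\frac1{|B|}\int_B\bigl(1+\|dg-I\|\bigr)^{c/\eps}\le2,\label{eq:main1}\\
\sup_{x\in B}\bigl|\delta_{1/r}\log(x^{-1}g(x))\bigr|\le C\eps .\label{eq:main2}
\end{gather}
If $f$ is $(1+\eps)$-quasiconformal on all of $G$, then $\Psi$ may be chosen to be a similarity.
\end{theorem}

\begin{proof}[Outline of proof]
We first prove a Caccioppoli inequality, which upgrades the convergence in Lemma \ref{lem:linear} to convergence of derivatives.
Next, by examining a ball on which $f$ is furthest from conformal, we bound the distance from $f$ to $\Conf(G)$ in $L^2$ by a multiple of $\eps$.
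We then show that on each smaller ball a similarity does as well.
Finally, we apply the John--Nirenberg inequality.
\end{proof}

Write $W(a)=|a|^2+|a|^Q$.
For a quasiconformal map $h$ on a ball $B$, we define
\[
N(h,B)=\Bigl(\int_B|u_h|^2+W(a_h)\Bigr)^{1/2},
\]
with the convention that $N(h,B)=\infty$ if $h$ takes the value $\infty$ in $B$.

\begin{lemma}\label{lem:Cacc}
Suppose that $h$ is $(1+\eps)$-quasiconformal on a neighbourhood of $\bar B_2$, where $\eps\le1$, and write $a=a_h$ and $v=\pi_1u_h$.
Then
\[
\int_{B_1}W(a)\lesssim\int_{B_2}\bigl(|v||a|+\eps|a|+\eps|v|\bigr)+\Bigl(\eps+\sup_{B_2}|v|\Bigr)\int_{B_2}W(a).
\]
\end{lemma}

\begin{proof}
Write $A=dh$, and take $\psi\in C_c^\infty(B_2)$ and $X\in\g_{-1}$.
Then $\psi\circ h^{-1}$ is a Sobolev function with compact support, so
\[
0=\int X(\psi\circ h^{-1})=\int|J(A)|\,(A^{-1}X)\psi .
\]
This means that $\dv(|J(A)|A^{-T})=0$.

The singular values of $A$ on $\g_{-1}$ lie in an interval $[\sigma,(1+\eps)\sigma]$.
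By \eqref{eq:J}, $\sigma^Q\le|J(A)|\le(1+\eps)^Q\sigma^Q$.
Hence
\[
|J(A)|A^{-T}=\mathcal A(A)+O(\eps|A|^{Q-1}),
\qquad\text{where}\quad\mathcal A(A)=(|A|/|I|)^{Q-2}A .
\]
The map $\mathcal A$ is a multiple of the gradient of $|A|^Q$, and satisfies the usual inequalities
\[
\langle\mathcal A(A)-I,a\rangle\gtrsim W(a)
\qquad\text{and}\qquad
|\mathcal A(A)-I|\lesssim|a|+|a|^{Q-1}.
\]

Now choose $\psi\ge0$ equal to $1$ on $B_1$, and test the equation $\dv(|J(A)|A^{-T}-I)=0$ against $\psi v$, which is in $W^{1,Q}$.
Since $\nabla v=a$, we obtain
\[
\int_{B_1}W(a)\lesssim\int_{B_2}|v|\bigl(|a|+|a|^{Q-1}\bigr)+\eps\int_{B_2}\bigl(1+|a|^{Q-1}\bigr)\bigl(|a|+|v|\bigr).
\]
As $Q\ge3$, we have $|a|^{Q-1}\le W(a)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:compact}
\begin{enumerate}[(i)]
\item
Suppose that $f_k$ is $(1+\eps_k)$-quasiconformal on $B_k$, where $\eps_k\to0$.
After passing to a subsequence and composing on the left with similarities, $f_k\to\mathrm{id}$ locally uniformly, and $N(f_k,B_r)\to0$ for every $r$.
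\item
Suppose that $h_k$ is $2$-quasiconformal on $B_4$ and that $N(h_k,B_4)\to0$.
Then $h_k\to\mathrm{id}$ uniformly on $B_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), normalise so that $f_k(e)=e$ and $\varrho(f_k(x_0),e)=1$ for a fixed $x_0\ne e$.
By uniform quasisymmetry, a subsequence converges locally uniformly to a quasisymmetric homeomorphism $f$ of $G$.
For every ball $B$, weak lower semicontinuity and \eqref{eq:J} show that
\[
\int_B\|df\|^Q\le\liminf_{k\to\infty}\int_B\|df_k\|^Q\le\liminf_{k\to\infty}(1+\eps_k)^Q|f_k(B)|\le|f(\bar B)| .
\]
Thus $\|df\|^Q\le|J(df)|$ almost everywhere.
Equality then holds in \eqref{eq:J}, so $f$ is $1$-quasiconformal, and is a similarity by Theorem \ref{thm:Liouville}.
We compose with $f^{-1}$.
Now $u_{f_k}\to0$ locally uniformly and $df_k$ is locally bounded in $L^Q$, so Lemma \ref{lem:Cacc}, rescaled, shows that $N(f_k,B_r)\to0$.

For (ii), every subsequence has a further subsequence that converges to the identity almost everywhere.
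Cover $\bar B_3$ by finitely many balls $B$ such that $\kappa_0B\subseteq B_4$.
On each of these, the maps are uniformly quasisymmetric and converge at two distinct points, so they are equicontinuous.
\end{proof}

\begin{lemma}\label{lem:key}
Suppose that $h_k$ is $(1+\eps_k)$-quasiconformal on $B_4$, and that $N(h_k,B_4)\le M_k$, where $M_k>0$, $M_k\to0$ and $\eps_k=o(M_k)$.
Then there exists $V\in\cf$ such that $|V|\lesssim1$ and, along a subsequence,
\[
N\bigl(\Exp(-M_kV)\circ h_k,B_1\bigr)=o(M_k).
\]
\end{lemma}

\begin{proof}
Write $u_k$ and $a_k$ as in Lemma \ref{lem:linear}.
By Lemma \ref{lem:compact}, $u_k\to0$ uniformly on $B_3$.
Where $|a_k|\le1$, the matrix $(I+a_k)^T(I+a_k)$ is within $O(\eps_k)$ of a multiple of $I$.
Hence $\dist(a_k,\co)\lesssim\eps_k+|a_k|^2$ there, and this inequality is trivial elsewhere.
The integral of the right hand side is $o(M_k)$.
By Lemma \ref{lem:linear}, we may suppose that $u_k/M_k\to V$ in $L^2(B_2)$, where $V\in\cf$.
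Since $\|V\|_{L^2(B_2)}\le1$, we see that $|V|\lesssim1$.

The map $h'_k=\Exp(-M_kV)\circ h_k$ is $(1+\eps_k)$-quasiconformal on $B_3$ for large $k$.
By \eqref{eq:compose},
\[
\|u_{h_k'}\|_{L^2(B_2)}=o(M_k),\qquad\sup_{B_2}|u_{h_k'}|\to0\qquad\text{and}\qquad N(h_k',B_2)\lesssim M_k .
\]
So every term on the right hand side of Lemma \ref{lem:Cacc}, applied to $h_k'$, is $o(M_k^2)$.
\end{proof}

We measure the distance from $f$ to the conformal group on a ball $B$ by
\[
\mathcal E(f,B)=\inf\bigl\{N(\Psi\circ f\circ\Lambda_B,B_1):\Psi\in\Conf(G)\bigr\}.
\]

\begin{lemma}\label{lem:top}
There exist $\eps_1>0$, $\kappa_1$ and $C_1$ such that $\mathcal E(f,B)\le C_1\eps$ whenever $f$ is $(1+\eps)$-quasiconformal on $\kappa_1B$ and $0<\eps\le\eps_1$.
\end{lemma}

\begin{proof}
Otherwise, for every $k$ there is a $(1+\eps_k)$-quasiconformal map $f_k$ on a domain $\Omega_k$ such that $0<\eps_k\le1/k$ and
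\[
M_k:=\sup\{\mathcal E(f_k,B):kB\subseteq\Omega_k\}>k\eps_k .
\]
Lemma \ref{lem:compact}(i), applied to arbitrary sequences of these balls, shows that $M_k\to0$.
Choose a ball on which $\mathcal E$ is at least $M_k/2$.
After a change of variables we may take it to be $B_1$, so that $B_k\subseteq\Omega_k$.
By the same lemma, we may suppose that $f_k\to\mathrm{id}$ locally uniformly.

Cover $\bar B_4$ by finitely many balls $B^1,\dots,B^m$ of radius $1/2$ with centres in $B_4$.
If $k\ge8$, then $kB^i\subseteq\Omega_k$, and so $\mathcal E(f_k,B^i)\le M_k$.
Undoing the rescaling in the definition of $\mathcal E$, we find $\Phi_k^i\in\Conf(G)$ such that
\[
N(\Phi^i_k\circ f_k,B^i)\lesssim M_k .
\]
By \eqref{eq:proper}, $\Phi_k^i\to\mathrm{id}$, and so $\Phi_k^i\circ f_k\to\mathrm{id}$ uniformly on $B_5$.

Suppose that $B^i$ meets $B^j$, and write $\Phi^j_k\circ(\Phi^i_k)^{-1}=\Exp(V_k)$, where $V_k\to0$.
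The first formula in \eqref{eq:compose}, with $h=\Phi_k^i\circ f_k$, gives
\[
|V_k|\lesssim\|V_k\|_{L^2(B^i\cap B^j)}\lesssim M_k+o(|V_k|).
\]
Thus $|V_k|\lesssim M_k$.
The union of the balls is connected, so every $\Phi^1_k\circ(\Phi^i_k)^{-1}$ is the exponential of a field of norm $O(M_k)$.
Applying \eqref{eq:compose} on each $B^i$, we deduce that
\[
N(\Phi_k^1\circ f_k,B_4)\lesssim M_k .
\]
Since $\eps_k=o(M_k)$, Lemma \ref{lem:key} now implies that $\mathcal E(f_k,B_1)=o(M_k)$ along a subsequence.
This contradicts the choice of the ball.
\end{proof}

\begin{lemma}\label{lem:decay}
There exist $\theta\in(0,1/4]$, $\eta>0$ and $C_2$ such that, if $h$ is $(1+\eps)$-quasiconformal on $B_4$ and both $\eps$ and $N(h,B_4)$ are at most $\eta$, then there is a similarity $S$ for which
\[
N(S\circ h\circ\delta_\theta,B_4)\le\tfrac12N(h,B_4)+C_2\eps .
\]
\end{lemma}

\begin{proof}
Fix $\theta$, and suppose that the conclusion fails for $h_k$ and $\eps_k$ when $\eta=1/k$ and $C_2=k$.
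Write $M_k=N(h_k,B_4)$.
When $S=\delta_\theta^{-1}$, the left hand side is at most $C_\theta M_k$.
Hence $M_k>0$ and $\eps_k=o(M_k)$.

Take $V$ from Lemma \ref{lem:key}, and write $V=V_0+V_+$, where $V_0$ has components of degree at most $0$ and $V_+$ has components of positive degree.
The map $S_k=\Exp(-M_kV_0)$ is a similarity.
By \eqref{eq:compose} and Lemma \ref{lem:key},
\[
\int_{B_1}|u_{S_k\circ h_k}-M_kV_+|^2+W(a_{S_k\circ h_k}-M_kDV_+)=o(M_k^2).
\]
Conjugating a map by $\delta_\theta$ replaces $u(x)$ and $a(x)$ by $\delta_\theta^{-1}u(\delta_\theta x)$ and $a(\delta_\theta x)$.
It therefore replaces $V_+$ and $DV_+$ by functions that are $O(\theta)$ on $B_4$.
Consequently
\[
\limsup_{k\to\infty}M_k^{-1}N(\delta_\theta^{-1}\circ S_k\circ h_k\circ\delta_\theta,B_4)\le C\theta,
\]
where $C$ does not depend on $\theta$.
This is a contradiction if $C\theta<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conformal}]
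We may suppose that $B=B_1$.
Set $\kappa=6\kappa_1$.
Lemma \ref{lem:top}, applied to $B_6$, provides $\Psi$ such that $g=\Psi\circ f$ satisfies
\begin{equation}\label{eq:start}
N(g,B_6)\lesssim\eps .
\end{equation}
Suppose that $f$ is globally defined.
By Lemma \ref{lem:compact}(i), if $\eps_0$ is small, then for every $s$ there is a similarity $S$ such that $N(S\circ f\circ\delta_s,B_4)\le\eta$.
Take $s=\frac32\theta^{-j}$, where $2^{-j}\le\eps$, and apply Lemma \ref{lem:decay} $j$ times.
We obtain \eqref{eq:start} with a similarity for $\Psi$.
From now on we use only \eqref{eq:start}.

For $x\in B_2$, we apply Lemma \ref{lem:decay} repeatedly, starting with the map $y\mapsto x^{-1}g(xy)$.
If $\eps_0$ is small, then all the resulting values of $N$ are $O(\eps)$ and at most $\eta$.
Hence for every ball $B'\subseteq B_2$ there is an invertible linear map $T$ of $\g_{-1}$ such that
\begin{equation}\label{eq:allballs}
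\frac1{|B'|}\int_{B'}\|T^{-1}dg-I\|^2\lesssim\eps^2 ,
\end{equation}
and we may take $T=I$ when $B'=B_2$.

Since $1+\|AA'-I\|\le(1+\|A-I\|)(1+\|A'-I\|)$, the formula
\[
d_*(A,A')=\log\bigl(1+\max\{\|A^{-1}A'-I\|,\|A'^{-1}A-I\|\}\bigr)
\]
defines a left-invariant metric on $\mathrm{GL}(\g_{-1})$.
Fix $L>0$, and set $w=\min\{d_*(I,dg),L\}$.
Let $\beta$ be the supremum of the mean oscillations of $w$ over the balls contained in $B_2$; this is finite.

Take $B'$ and $T$ as in \eqref{eq:allballs}, write $t=\min\{d_*(I,T),L\}$, and let $Z$ be the subset of $B'$ on which $\|T^{-1}dg-I\|>1/2$.
Then $|Z|\lesssim\eps^2|B'|$, and off $Z$ we have $|w-t|\le d_*(T,dg)\lesssim\|T^{-1}dg-I\|$.
By \eqref{eq:allballs}, \eqref{eq:JN} and the Cauchy--Schwarz inequality,
\[
\int_{B'\setminus Z}|w-t|\lesssim\eps|B'|
\qquad\text{and}\qquad
\int_Z|w-w_{B'}|\lesssim\eps\beta|B'| .
\]
Further,
\[
|B'\setminus Z|\,(w_{B'}-t)=\int_{B'\setminus Z}(w-t)+\int_Z(w-w_{B'}).
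\]
Hence $|w_{B'}-t|$ and the mean oscillation of $w$ on $B'$ are both $O(\eps+\eps\beta)$.
For small $\eps_0$, it follows that $\beta\lesssim\eps$, and then that $w_{B_2}\lesssim\eps$.
We apply \eqref{eq:JN} on $B_2$ and let $L\to\infty$, to conclude that
\[
\int_{B_2}\bigl(1+\|dg-I\|\bigr)^{c/\eps}\lesssim1 .
\]
By H\"older's inequality, \eqref{eq:main1} holds with a smaller $c$.

As $s\le(1+s)\log(1+s)$ for $s\ge0$, the last estimate implies that $\|a_g\|_{L^{2Q}(B_2)}\lesssim\eps$ if $\eps_0$ is small.
By Lemma \ref{lem:compact}(ii), we may also suppose that $|u_g|\le1$ on $B_2$.
Now Morrey's inequality, \eqref{eq:layers} and \eqref{eq:start} show by induction on $j$ that $|\pi_ju_g|\lesssim\eps$ on $B_{2-j/\ell}$.
This proves \eqref{eq:main2}.
\end{proof}

\begin{corollary}
If $0<\eps\le\eps_0$, then the differential of every $(1+\eps)$-quasiconformal map of a domain in $G$ is locally in $L^{c/\eps}$.
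Further, in Theorem \ref{thm:conformal}, if $1\le p\le c/2\eps$, then
\[
\Bigl(\frac1{|B|}\int_B\|dg-I\|^p\Bigr)^{1/p}\lesssim p\,\eps ,
\]
with a constant that does not depend on $p$.
\end{corollary}

\begin{proof}
The first statement holds because $\Psi^{-1}$ is smooth.
For the second, set $w=\log(1+\|dg-I\|)$, so that $\|dg-I\|\le we^w$.
By \eqref{eq:main1}, the normalised $L^{2p}$ norms of $w$ and $e^w$ are $O(p\eps)$ and $O(1)$.
\end{proof}

\begin{remark}
The linear dependence on $\eps$ cannot be improved.
If $\g$ has a strata-preserving derivation that is not conformal, then for all small $\eps$ there is an automorphism $f$ with distortion exactly $1+\eps$.
For every conformal $\Psi$, we then have $\|d(\Psi\circ f)-I\|\gtrsim\eps$ at every point.
The radial stretch maps of $\R^n$ show that the order of the exponent $c/\eps$ cannot be improved in general either.
\end{remark}

\section{Extension of Lipschitz maps}

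In this section, we construct our substitute for a Lipschitz extension.

We need the centre of mass of a compactly supported probability measure $\nu$ on $G$ (see \cite{BK} and \cite[Section 1]{KMX2}).
This is the unique point $z$ such that $\int\log(z^{-1}y)\,d\nu(y)=0$, and $\log z$ is a polynomial in the moments of $\nu$ in exponential coordinates.
By uniqueness, the centre of mass commutes with left translations and with endomorphisms of $G$, and it is $e$ if $\nu$ is invariant under inversion.

\begin{theorem}\label{thm:extension}
Suppose that $E$ is a nonempty compact subset of $\bar B_5$ and that $f:E\to G$ is $L$-Lipschitz, and write $\rho(x)=\varrho(x,E)$.
Then there are a continuous map $F:B_4\to G$, with $u_F\in W^{1,\infty}(B_4)$, and a function $\Gamma:B_4\to\End(\g_{-1})$, with $\dv\Gamma=0$, such that
\begin{enumerate}[(i)]
\item
$F=f$ on $E\cap B_4$, and $\varrho(F(x),F(y))\le C(\varrho(x,y)+\rho(x)+\rho(y))$;
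\item
$|\omega_F|+|\Gamma|\le C$ almost everywhere;
\item
$\omega_F=df$ and $\Gamma=\cof df$ at almost every point of $E\cap B_4$ at which $f$ is approximately Pansu differentiable.
\end{enumerate}
The constant $C$ depends only on $G$ and $L$.
\end{theorem}

\begin{proof}
In this proof, constants may depend on $L$.
Extend $f$ to $G$ by giving it, at each point $x$, its value at a nearest point of $E$, chosen measurably.
Then
\begin{equation}\label{eq:coarse}
\varrho(f(x),f(y))\lesssim\varrho(x,y)+\rho(x)+\rho(y).
\end{equation}

A Whitney partition of unity provides a smooth function $\tilde\rho$ on $G\setminus E$ that is comparable to $\rho$ and whose horizontal derivatives of order $m$ are $O(\rho^{1-m})$.
Set $\tilde\rho=0$ on $E$.
Take a smooth nondecreasing function $\chi$ such that $\chi=1$ on $[0,1]$ and $\chi(s)=s$ when $s\ge2$.
For $\eta\in(0,1)$, define
\[
t(x)=\eta\,\chi(\tilde\rho(x)/\eta).
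\]
Then $t$ is smooth and comparable to $\eta+\rho$, and its horizontal derivatives of order $m$ are $O(t^{1-m})$.

Fix a probability measure $\mu$ with a smooth density, supported in $B_1$ and invariant under inversion.
We define $F_\eta(x)$ to be the centre of mass of the image of $\mu$ under the map $y\mapsto f(x\,\delta_{t(x)}y)$.
The moments of this measure are integrals of fixed locally bounded functions against a density that depends smoothly on $x$.
Hence $F_\eta$ is smooth.

\emph{Estimates at the scale $t$.}
Fix $x_0\in B_4$, write $t_0=t(x_0)$, and set
\[
\hat f(y)=\delta_{t_0}^{-1}\bigl(f(x_0)^{-1}f(x_0\,\delta_{t_0}y)\bigr).
\]
Define $\hat F$ in the same way, with $F_\eta(x_0\,\delta_{t_0}y)$ in place of $f(x_0\,\delta_{t_0}y)$.
By equivariance, $\hat F$ is obtained from $\hat f$ by the construction above, with the scale function $y\mapsto t(x_0\,\delta_{t_0}y)/t_0$.
This function equals $1$ at $e$, and its derivatives there are bounded uniformly in $x_0$ and $\eta$.
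By \eqref{eq:coarse}, $\hat f$ is uniformly bounded on $B_2$.
Consequently, $\hat F$ and each of its derivatives are bounded at $e$, uniformly in $x_0$ and $\eta$.
In particular,
\begin{equation}\label{eq:close}
\varrho(F_\eta(x_0),f(x_0))\lesssim t_0 .
\end{equation}

Let $\omega$ and $\hat\omega$ be the full differentials of $F_\eta$ and $\hat F$, viewed as endomorphisms of $\g$ by means of the left-invariant frames.
Then
\begin{equation}\label{eq:conj}
\omega(x_0\,\delta_{t_0}y)=\delta_{t_0}\,\hat\omega(y)\,\delta_{t_0}^{-1}.
\end{equation}
For $X\in\g_{-1}$, it follows that $\pi_j\omega(x_0)X=t_0^{j-1}\pi_j\hat\omega(e)X$.
Since $t_0\lesssim1$, the restriction of $\omega$ to $\g_{-1}$ is uniformly bounded.

\emph{The cofactor.}
Take $X\in\g_{-1}$.
The contraction $\iota_X\mathrm{vol}$ of the Haar volume form is closed, and its pullback under $F_\eta$ is $\iota_\Theta\mathrm{vol}$, where $\Theta=\adj(\omega)X$.
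Thus, writing $\Theta=\sum_Y\Theta^YY$ in a basis of $\g$ that is adapted to the stratification and contains $X_1,\dots,X_d$, we have
\[
\sum_YY\Theta^Y=0 .
\]
Each basis vector $Y$ in $\g_{-j}$ is a sum of commutators of horizontal fields.
As a differential operator, it may therefore be written as $\sum_iX_iL_i^Y$, where $L_i^Y$ is left-invariant and homogeneous of degree $j-1$.
When $Y=X_m$, we take $L_i^Y$ to be $1$ if $i=m$ and $0$ otherwise.
Define $\Gamma_\eta$ by
\[
\langle\Gamma_\eta X_i,X\rangle=\sum_YL_i^Y\Theta^Y .
\]
Then $\dv\Gamma_\eta=0$.

Let $\hat\Theta$ and $\hat\Gamma$ be the corresponding objects for $\hat F$.
By \eqref{eq:conj}, $\Theta^Y(x_0\,\delta_{t_0}y)=t_0^{j-1}\hat\Theta^Y(y)$ when $Y\in\g_{-j}$.
The factor $t_0^{j-1}$ is cancelled when we apply $L_i^Y$, and so $\Gamma_\eta(x_0)=\hat\Gamma(e)$.
Hence $\Gamma_\eta$ is uniformly bounded.

\emph{The limit.}
Now let $\eta\to0$.
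Near a point outside $E$, the map $F_\eta$ is eventually independent of $\eta$.
On $E$, it tends to $f$, by \eqref{eq:close}.
So $F_\eta$ converges pointwise and boundedly to a map $F$.
By \eqref{eq:coarse} and \eqref{eq:close}, $F$ satisfies (i), and hence is continuous.

Suppose that $x_0$ is a density point of $E$ at which $f$ has approximate differential $A$.
Then $t=\eta$ on $B(x_0,c\eta)$, and $\hat f$ converges, boundedly and in measure on $B_2$, to the endomorphism of $G$ with differential $A$.
Our construction, with a constant scale function, leaves endomorphisms unchanged, because $\mu$ has centre of mass $e$.
Thus $\hat F$ converges to this endomorphism in $C^\infty$ near $e$.
In particular, $\hat\omega\to A$, and $\hat\Theta$ tends to the constant horizontal vector $\adj(A)X$.
It follows that $\omega(x_0)X\to AX$ and $\Gamma_\eta(x_0)\to\cof A$.

Finally, we pass to a weak$^*$ limit along a subsequence in the equation $\dv\Gamma_\eta=0$ and in equation \eqref{eq:u} for $F_\eta$.
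This shows that $u_F\in W^{1,\infty}(B_4)$, and gives $\Gamma$, (ii) and (iii).
\end{proof}

\section{Geometric rigidity}

We now use Theorem \ref{thm:extension} to prove our second main result.

\begin{theorem}\label{thm:rigidity}
Suppose that $1<p<\infty$.
There is a constant $C$, depending only on $G$ and $p$, such that, for every ball $B$ and every $f\in W^{1,p}(100B;G)$, there exists $R\in\SO$ for which
\[
\|df-R\|_{L^p(B)}\le C\,\|\dist(df,\SO)\|_{L^p(100B)} .
\]
\end{theorem}

In the lemmas that follow, $f\in W^{1,p}(B_{50};G)$, and we write
\[
\gamma(f)=\|\dist(df,\SO)\|_{L^p(B_{50})}
\qquad\text{and}\qquad
S(f,B)=\min_{R\in\SO}\|df-R\|_{L^p(B)} .
\]

\begin{lemma}\label{lem:truncate}
If $\gamma=\gamma(f)$ is small enough, then there are a continuous map $F:B_4\to G$, with $u_F\in W^{1,\infty}(B_4)$ and $|\omega_F|\lesssim1$, and a function $\Gamma$, with $\dv\Gamma=0$, such that
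\begin{gather*}
\|\omega_F-df\|_{L^p(B_4)}+\|\Gamma-\pi_1\omega_F\|_{L^p(B_4)}\lesssim\gamma,\\
\varrho(F(x),F(y))\lesssim\varrho(x,y)+\gamma^{p/Q}\qquad\forall x,y\in B_4 .
\end{gather*}
\end{lemma}

\begin{proof}
Write $\zeta=\dist(df,\SO)$, extended by $0$, so that $|df|\le\sqrt d+\zeta$.
By \eqref{eq:pointwise}, there is a compact set $E$, equal up to a null set to $\{x\in B_5:\mathcal M\zeta(x)\le1\}$, on which $f$ agrees almost everywhere with an $L$-Lipschitz map, where $L\lesssim1$.
By the maximal theorem, $|B_5\setminus E|\lesssim\gamma^p$.
Hence
\[
\int_{B_5\setminus E}|df|^p\lesssim\gamma^p
\qquad\text{and}\qquad
\sup_{x\in B_4}\varrho(x,E)\lesssim\gamma^{p/Q} .
\]

Take $F$ and $\Gamma$ from Theorem \ref{thm:extension}.
Almost everywhere on $E$, we have $\omega_F=df$ and $\zeta\le1$.
Since $\cof$ is polynomial and is the identity on $\SO$, it follows that $|\Gamma-\pi_1\omega_F|\lesssim\zeta$ there.
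Off $E$, both $\omega_F$ and $\Gamma$ are bounded.
The estimates follow.
\end{proof}

Note that $v=\pi_1\log F$ satisfies $\nabla v=\pi_1\omega_F$, and therefore
\begin{equation}\label{eq:harmonic}
\Delta v=\dv(\pi_1\omega_F-\Gamma).
\end{equation}

\begin{lemma}\label{lem:qualitative}
Suppose that $\gamma(f_k)\to0$.
Let $F_k$ be given by Lemma \ref{lem:truncate}, and compose $f_k$ and $F_k$ with a left translation so that $F_k(e)=e$.
Then, along a subsequence, $F_k$ converges uniformly on $B_4$ to an automorphism with differential $R$ in $\SO$, and $df_k\to R$ in $L^p(B_3)$.
\end{lemma}

\begin{proof}
By the last estimate of Lemma \ref{lem:truncate}, a subsequence of $F_k$ converges uniformly to a Lipschitz map $f$.
By \eqref{eq:harmonic}, $\pi_1\log f$ is harmonic, and hence smooth.
We apply \eqref{eq:CZ} to $\pi_1\log F_k-\pi_1\log f$, and deduce that $df_k\to df$ locally in $L^p$ on $B_4$.
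Thus $df$ is smooth and takes values in $\SO$.

By \eqref{eq:u}, the horizontal derivatives of $\pi_ju_f$ are polynomials in $df$ and the lower layers of $u_f$.
By induction on $j$ and hypoellipticity, $f$ is smooth.
It is therefore a local isometry, and is affine by Theorem \ref{thm:Liouville}.
\end{proof}

\begin{lemma}\label{lem:twoscale}
For every $\sigma>0$, there exists $C_\sigma$ such that, for all $f\in W^{1,p}(B_{50};G)$,
\[
S(f,B_1)\le\sigma S(f,B_{50})+C_\sigma\gamma(f).
\]
\end{lemma}

\begin{proof}
Otherwise there are maps $f_k$ such that
\begin{equation}\label{eq:contra}
S(f_k,B_1)>\sigma M_k+k\gamma_k,
\end{equation}
where $M_k=S(f_k,B_{50})$ and $\gamma_k=\gamma(f_k)$.
Since $S(f_k,B_1)\lesssim1+\gamma_k$, we see that $\gamma_k\to0$.
By Lemma \ref{lem:qualitative}, $S(f_k,B_1)\to0$, and so $M_k\to0$.
Since $S(f_k,B_1)\le M_k$, we also have $M_k>0$ and $\gamma_k=o(M_k)$.
Composing with automorphisms, we may suppose that $\|df_k-I\|_{L^p(B_{50})}=M_k$.
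Then, by Lemma \ref{lem:qualitative}, $F_k\to\mathrm{id}$ uniformly on $B_4$.

The $j$th layer of
\[
\int_{B_3}\log\bigl(x^{-1}yF_k(x)\bigr)\,dx
\]
is $|B_3|\,\pi_j\log y$ plus a polynomial in the lower layers of $\log y$, whose coefficients depend continuously on $F_k$.
So the integral vanishes for a unique point $y=y_k$, and $y_k\to e$.
After translating by $y_k$, we may suppose that $u_k=u_{F_k}$ has mean zero on $B_3$; it still tends to $0$ uniformly.

Write $a_k=a_{F_k}$.
These functions are uniformly bounded, and $\|a_k\|_{L^p(B_3)}\lesssim M_k$ by Lemma \ref{lem:truncate}.
The Poincar\'e inequality and \eqref{eq:layers} show, layer by layer, that $\|u_k\|_{L^p(B_3)}\lesssim M_k$.
Next, $\dist(R-I,\so)\lesssim|R-I|^2$ for all $R\in\SO$, and so
\[
\dist(a_k,\so)\lesssim|\omega_{F_k}-df_k|+\dist(df_k,\SO)+|a_k|^2 .
\]
The integral of the right hand side over $B_3$ is $O(\gamma_k+M_k^{\min\{p,2\}})$, which is $o(M_k)$.
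By Lemma \ref{lem:linear}, we may suppose that $u_k/M_k\to V$ in $L^p(B_2)$, where $V\in\cf$ and $DV$ takes values in $\so$.

The flow of $V$ consists of isometries, and so is affine.
Hence $DV$ is a constant $b$, and $\exp(tb)\in\SO$ for all $t$.
In particular, $\nabla\pi_1V=b$, so $\pi_1V$ is harmonic.
The function $x\mapsto\pi_1\log x$ is also harmonic.
Therefore $\pi_1u_k-M_k\pi_1V$ satisfies \eqref{eq:harmonic}, and by \eqref{eq:CZ},
\[
\|\pi_1a_k-M_kb\|_{L^p(B_1)}\lesssim\|u_k-M_kV\|_{L^p(B_2)}+\gamma_k=o(M_k).
\]
By Lemma \ref{lem:truncate} again, $\|df_k-\exp(M_kb)\|_{L^p(B_1)}=o(M_k)$.
This contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Cover $\bar B_{50}$ by finitely many balls of radius $1/2$ with centres in $B_{50}$.
When two of these meet, the corresponding minimisers in the definition of $S$ differ by at most a multiple of the sum of the two values of $S$.
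By connectedness and scaling, there is a constant $C_0$ such that
\begin{equation}\label{eq:chain}
S(f,B(x,50r))\le C_0\sup\{S(f,B(y,r/2)):y\in B(x,50r)\}
\end{equation}
whenever these balls lie in the domain of $f$.

Let $M$ be the supremum of $S(f,B')$ over the balls $B'$ such that $100B'\subseteq100B$.
This is finite, because $df\in L^p(100B)$.
If $B(x,r)$ is such a ball, then so is $B(y,r/2)$ for every $y\in B(x,50r)$.
Lemma \ref{lem:twoscale} is invariant under translations and dilations, and together with \eqref{eq:chain} it shows that
\[
M\le\sigma C_0M+C_\sigma\|\dist(df,\SO)\|_{L^p(100B)} .
\]
We take $\sigma=1/2C_0$.
\end{proof}

We conclude with the analogue of John's theorem \cite{John}.
Injectivity is not assumed.

\begin{corollary}
Suppose that $f\in W^{1,2}(300B;G)$ and that $\dist(df,\SO)\le\eps$ almost everywhere, where $\eps>0$.
Then there exists $R\in\SO$ such that
\[
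\frac1{|B|}\int_B\exp\bigl(c\,|df-R|/\eps\bigr)\le2 .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:rigidity}, the mean oscillation of $df$ is $O(\eps)$ on every ball contained in $B$, and the mean of $df$ on $B$ is within $O(\eps)$ of $\SO$.
Apply \eqref{eq:JN}, and decrease $c$.
\end{proof}

\end{document}
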